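\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={160mm,230mm},centering]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rk}[Thm]{Remark}
\newtheorem{Obs}[Thm]{Observation}
\newtheorem{Con}[Thm]{Construction}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\edim}{\operatorname{edim}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\IA}{\mathbb{A}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\mm}{\mathfrak{m}}
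\newcommand{\tF}{\widetilde F}
\newcommand{\tg}{\widetilde g}
\numberwithin{equation}{section}

\begin{document}

\title[Resolving quasi-excellent schemes]{Resolving quasi-excellent schemes using stack-theoretic blow-ups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every reduced quasi-excellent noetherian scheme, in any dimension and in equal or mixed characteristic, has a resolution of singularities by a regular Artin stack with finite stabilizers. The resolution does not change the regular locus and is functorial for all regular morphisms. Its steps are weighted blow-ups whose centers exist only on a smooth cover and descend by means of a groupoid. An invariant drops at every step. The stabilizers are allowed to be wild.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Grothendieck asked whether every reduced quasi-excellent scheme admits a resolution of singularities \cite[IV, 7.9.6]{EGA}. In characteristic zero the answer is yes, even functorially for regular morphisms, by work of Hironaka and Temkin \cite{Tem12}. It is also yes in dimension at most three \cite{CP}.

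In characteristic zero, stack-theoretic weighted blow-ups give a very short algorithm: one blows up the worst locus, and the singularities improve at once \cite{ATW,McQ,Tem25}. Abramovich, Quek and Schober \cite{AQS} asked what this method gives in characteristic $p$, and carried it out for plane curves; see also \cite{AQS2}. They pointed out that the charts of the resulting Artin stacks grow in dimension, which obstructs induction. From dimension two on there is a further obstacle, due to W{\l}odarczyk: the best weighted centers at the points of the worst locus need not fit together, see \cite{Tem23}.

We overcome both obstacles by enlarging the class of blow-ups. All schemes and stacks below are noetherian. A stack is called reduced, excellent, and so on, if it has a smooth cover by such a scheme.

\begin{Thm}\label{Thm:Main1}
Let $S$ be a reduced, excellent, locally equidimensional scheme or Artin stack which is not regular.
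\begin{enumerate}
\item\label{It:center} There is an upper semicontinuous invariant $\inv$ on $S$, preserved by regular morphisms. Along the locus $Z$ where it is maximal there is an optimal weighted center $J$ on a smooth cover of $S$. Any two such centers are linked.
\item\label{It:proper} The linked weighted blow-up $\Bl_J(S)\to S$ is proper and birational, has finite diagonal, and is an isomorphism outside $Z$.
\item\label{It:drop} At every point of $\Bl_J(S)$ over $Z$ the invariant is strictly smaller than it is on $Z$.
\end{enumerate}
\end{Thm}

The terms \emph{optimal} and \emph{linked} are defined in Section~\ref{Sec:unique}. Iteration gives our main result.

\begin{Thm}\label{Thm:Main2}
Let $S$ be a reduced quasi-excellent scheme or Artin stack. There is a sequence
\[
S_r\to\dots\to S_1\to S_0\to S,
\]
consisting of the normalization followed by linked weighted blow-ups, with these properties.
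\begin{enumerate}
\item The stack $S_r$ is regular.
\item The morphism $S_r\to S$ is proper and birational, has finite diagonal, and is an isomorphism over the regular locus of $S$.
\item If $T\to S$ is a regular morphism with $T$ quasi-excellent, the sequence for $T$ is the pullback of the sequence for $S$, with trivial steps omitted.
\end{enumerate}
\end{Thm}

There is no base ring and no condition on the residue fields. For instance, the theorem applies to every complete local domain of mixed characteristic. Applied to a quotient stack, it shows that actions of smooth algebraic groups lift to the resolution.

We compare this with earlier results valid in all dimensions. De Jong's Galois alterations \cite{dJ} give regular Deligne--Mumford stacks for schemes of finite type over a field or over $\IZ$. They are birational only up to a purely inseparable extension, and they neither preserve the regular locus nor are functorial. Gabber's theorem \cite{ILO} covers all quasi-excellent schemes, but it is local and not birational. Perry and Schreieder \cite{PS} sketch resolution for varieties over perfect fields whose characteristic is large relative to the dimension. They also report an anonymous Lean project containing a proof in every positive characteristic, which we have not seen. Other proofs are announced in \cite{Hu,Tian}. As far as we know these works concern varieties over a field, and we use none of them.

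\medskip

The idea is visible on W{\l}odarczyk's example, the surface $u^2+xv^2=0$ in characteristic $2$. At the singular point $x=\tau^2$ the best center is $\bigl((u+\tau v)^2,\,v^3,\,(x+\tau^2)^3\bigr)$. These centers depend on $\sqrt x$, so they do not form a family over the singular line. We therefore adjoin a variable $t$, and on $S\times\IA^1$ we take the center
\[
J=\bigl((u+tv)^2,\ v^3,\ (x+t^2)^3\bigr),
\]
whose coordinates have weights $\frac12,\frac13,\frac13$. Its two pullbacks to $S\times\IA^2$ differ. They become equal once we add to both the coordinate $a=t_2-t_1$ with weight $\frac16$. We call $a$ an \emph{arrow}. The arrows make the degeneration to the weighted normal cone into a groupoid, which acts on the cone by
\[
(u',v',x')\mapsto(u'+av',\ v',\ x'+a^2).
\]
A weighted blow-up removes the origin of the cone. We remove its whole orbit $\{u'=v'=0\}$, which is exactly where the singularity has failed to improve. Our invariant counts the weights of the coordinates \emph{minus} the weights of the arrows, so it does not notice that the charts grow.

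Several ingredients have well-known sources. Lowering weights until the initial form changes is Hironaka's preparation of the characteristic polyhedron \cite{Hir}, as used in \cite{McQ,AQS}. Our symmetry groups are weighted versions of the ridge of Hironaka and Giraud \cite{Gir}. The presentation of a blow-up by an extended Rees algebra comes from \cite{QR,Wlo}.

\begin{Rk}[What is not proved]
We do not obtain a resolution by a scheme. Our stabilizers need not be linearly reductive, so Bergh's destackification \cite{Ber} does not apply. We also make no claim that the exceptional locus has normal crossings.
\end{Rk}

Besides standard commutative algebra and facts on algebraic groups, we use three results.
\begin{itemize}
\item[(A)] Over a quasi-excellent henselian local ring, a solution in the completion of a finite system of polynomial equations can be approximated to any order by solutions in the ring \cite{Pop}.
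\item[(B)] Let $A^k\to A^l\to A$ be an exact complex over a noetherian local ring. Every complex congruent to it modulo a sufficiently high power of the maximal ideal is exact, and its cokernel has the same Hilbert function \cite[\S3]{CdJ}.
\item[(C)] Algebraically closed nontrivially valued fields are model complete, and definable subsets of their value groups are finite unions of points and intervals; see \cite{HHM}.
\end{itemize}

\subsection*{Outline of the article}
Section~\ref{Sec:cones} treats symmetries of weighted cones and proves the finiteness statement behind termination. Section~\ref{Sec:frames} introduces centers and their arrows. The optimal center is constructed formally in Section~\ref{Sec:exists}, and Section~\ref{Sec:unique} shows that it is unique and algebraic. The blow-up is defined in Section~\ref{Sec:blowup}, where we prove Theorem~\ref{Thm:Main1}\eqref{It:proper}. Section~\ref{Sec:drops} completes the proofs of both theorems.

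\section{Symmetries of a weighted cone}\label{Sec:cones}

Let $\kappa$ be a field and let $X=(X_1,\dots,X_n)$ be variables with weights $\omega_i\in\IQ_{>0}$. A \emph{system} is a vector space $F\subset\kappa[X]$ of weighted homogeneous polynomials of degree $1$. Groups, stabilizers and orbits are formed over $\bar\kappa$ and always carry the reduced structure.

Let $\cU$ be the unipotent group of \emph{triangular} automorphisms
\[
X_i\mapsto X_i+(\text{terms of degree}<\omega_i).
\]
Constant terms are allowed. The coefficient of $X^\beta$ in the image of $X_i$ is a coordinate on $\cU$ of positive weight $\omega_i-\omega\cdot\beta$. For $\theta>0$, let $\cU^\theta$ be the subgroup where the coordinates of weight $<\theta$ vanish. Let $G(F)\subset\cU$ be the subgroup fixing every element of $F$, and put $G^\theta(F)=G(F)\cap\cU^\theta$.

We use the following facts freely. A smooth affine variety with a positive grading is a graded affine space; this applies to $G^\theta(F)$. A graded morphism between such spaces has a graded section if its differential at the origin is surjective. The coordinates of weight $\theta$ define a homomorphism from $\cU^\theta$ to a vector space, and it maps smooth graded subgroups onto linear subspaces. Orbits of unipotent groups on affine varieties are closed.

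\begin{Def}
Let $F_\theta$ be the system in the variables of weight $\ge\theta$ obtained by setting the other variables to zero. Put
\[
c_F(\theta):=\text{the codimension of the orbit }G^\theta(F_\theta)\cdot0 .
\]
For small $\theta$ this is the codimension $c_F(0)$ of $G(F)\cdot 0$. We call $F$ \emph{minimal} if, for every $\theta$, the group $G^\theta(F_\theta)$ fixes the variables of weight $\theta$. For two such step functions we write $c\prec c'$ if $c(\theta)>c'(\theta)$ at the largest $\theta$ where they differ.
\end{Def}

\begin{Obs}\label{Obs:restrict}
Suppose that $\gamma\in G(F)$ and that $\gamma(0)$ lies in the subspace where the variables of weight $<\theta$ vanish. Then $\gamma$ preserves this subspace and restricts to an element of $G(F_\theta)$. In particular $c_{F_\theta}(0)\le c_F(0)$.
\end{Obs}

In the rest of this section the variables are ordered by decreasing weight. We write $\cU_r$ for the triangular group of the first $r$ variables.

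\begin{Lem}\label{Lem:bound}
Let $F$ be minimal. If $G(F)\cdot0$ projects onto the affine space with coordinates $Z=(X_{r+1},\dots,X_n)$, then $n-r\le\dim\cU_r$.
\end{Lem}

\begin{proof}
Assume $\kappa=\bar\kappa$. Let $G=G(F)$ and let $H$ be the stabilizer of $0$. Every vector field $D\in\Lie G$ vanishes at $0$. Indeed, we may assume that $D$ is homogeneous and lowers degrees by $w$. It is then tangent to $G^w(F)$. This group restricts to a subgroup of $G^w(F_w)$, so it fixes the variables of weight $w$.

The group $G$ acts transitively on $Z$-space. By conjugation, $\Lie G$ therefore kills $Z$. So each $D$ restricts on the fiber over a point $z$ to an element $D|_z\in\Lie\cU_r$, and the rank of $D\mapsto D|_z$ does not depend on $z$. Choose homogeneous $D_1,\dots,D_k$ such that the $D_i|_0$ form a basis of the image at $0$. By homogeneity the $D_i|_z$ are independent for every $z$. Hence every homogeneous $D\in\Lie G$ can be written as $\sum h_i(Z)D_i$ with homogeneous polynomials $h_i$.

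Suppose that $D|_0=0$, so that $h_i(0)=0$. Choose a graded curve $\gamma_i(t)$ in $G$ tangent to $D_i$. The degree of $h_i$ is smaller than the weight of $t$, so the maps
\[
X\mapsto\gamma_i\bigl(t\,h_i(Z)\bigr)X
\]
are triangular. They fix $F$ and the origin, and so form a curve in $H$ tangent to $h_iD_i$. Thus $D\in\Lie H$. It follows that $n-r\le\dim G-\dim H\le k\le\dim\cU_r$.
\end{proof}

\begin{Lem}\label{Lem:subsequence}
Consider an infinite sequence of minimal systems $F$, over arbitrary fields, with $c_F(0)\le m$. There are a number $r$ and a subsequence along which the first $r$ weights are constant, and along which either there are exactly $r$ variables or $\omega_{r+1}\to0$.
\end{Lem}

\begin{proof}
After a linear change of variables, the tangent space of $G(F)\cdot0$ at $0$ is defined by the vanishing of at most $m$ variables. Call these \emph{normal}, and list them first among the variables of their weight.

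If $\omega_{r+1}<\omega_r$, minimality forces $F_{\omega_{r+1}}$ to involve a variable of weight $\omega_{r+1}$. So $\omega_{r+1}=(1-\sum_{i\le r}\beta_i\omega_i)/j$ with integers $\beta_i\ge0$ and $j\ge1$. Given the first $r$ weights, this leaves finitely many values above any positive bound.

Suppose the lemma fails. Passing to nested subsequences, we then fix the weight of each $X_r$ in turn, and also whether it is normal. There is an $r_0$ such that no index $r>r_0$ is normal. Take $r>r_0+\dim\cU_{r_0}$, take a system $F$ in the $r$-th subsequence, and put $\theta=\omega_r$. No variable of index $>r_0$ and weight $\ge\theta$ is normal. The orbit is the graph of a graded map on its tangent space. It therefore contains points at which these variables take arbitrary values and all variables of weight $<\theta$ vanish. By Observation~\ref{Obs:restrict}, the system $F_\theta$ contradicts Lemma~\ref{Lem:bound}.
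\end{proof}

\begin{Prop}\label{Prop:wellordered}
The functions $c_F$, for $F$ minimal with $c_F(0)\le m$, are well-ordered by $\prec$. Only finitely many lists of weights occur among the minimal systems with a given $c_F$.
\end{Prop}

\begin{proof}
Apply Lemma~\ref{Lem:subsequence} to a sequence violating either claim. Let $F'$ be the restriction of $F$ to the first $r$ variables. The function $c_{F'}$ has values in $\{0,\dots,r\}$ and jumps only at weights of $\cU_r$. So we may assume that it is a fixed function $c_*$. If there are exactly $r$ variables, both $c_F$ and the weights are constant, which is a contradiction.

Otherwise $c_F=c_*$ above $\omega_{r+1}$, while $c_F(\omega_{r+1})>c_*(0)$ by minimality and Observation~\ref{Obs:restrict}. Since $\omega_{r+1}\to0$, a subsequence of the $c_F$ is strictly increasing for $\prec$. This is again a contradiction.
\end{proof}

\section{Centers and frames}\label{Sec:frames}

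From now on all weights lie in $(0,\frac12]\cap\IQ$. We build admissibility into the notion of center.

\begin{Def}
A \emph{center} on a scheme is a family of ideals $J=(J_\lambda)_{\lambda\in\IQ}$ which locally is either trivial or of the following form. There are functions $x_1,\dots,x_n$ with weights $\omega_i$ such that
\begin{itemize}
\item $J_\lambda$ is generated by the monomials in $x$ of weight $\ge\lambda$;
\item the scheme $V=V(J):=V(x)$ is regular;
\item the map $\cO_V[X]\to\gr_J\cO$ is bijective in degrees $<1$.
\end{itemize}
The kernel in degree $1$ gives a system $F\subset\kappa(q)[X]$ at each point $q\in V$.
\end{Def}

Centers pull back under regular morphisms. To compare with \cite{AQS}, let $y$ lift a regular system of parameters of $V$ at $q$. Write the completed local ring as a quotient of a regular local ring with parameters $(x,y)$. The third condition says that the kernel lies in $J_1\subset\mm^2$. So the presentation is minimal, and $(x_1^{1/\omega_1},\dots,x_n^{1/\omega_n})$ is admissible for the kernel.

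Until the end of Proposition~\ref{Prop:unique} we fix a complete regular local ring $R$ and an ideal $I\subset\mm_R^2$. A \emph{formal chart} $R'$ is the completion of a smooth $R$-algebra at a prime over $\mm_R$. We write $\kappa$ for its residue field. Let $R''$ be the completion of the tensor square of this algebra at the corresponding point of the diagonal. There are two maps $p_1,p_2\colon R'\to R''$, and we regard $p_1$ as an inclusion.

\begin{Def}
Let $0\le\theta\le\frac12$. A \emph{frame of level $\theta$} consists of regular parameters $(x,y)$ of $R'$, generators $(a,\delta)$ of the ideal of the diagonal with $R''=R'[[a,\delta]]$, and weights $\omega_i,u_j\ge\theta$ for the $x_i$ and the $a_j$. Give $y$ and $\delta$ the weight $\theta$, and let $v$ be the resulting monomial valuation on $R''$. We require:
\begin{itemize}
\item[(F1)] $v(I)\ge1$;
\item[(F2)] $v(p_2x_i)\ge\omega_i$ for all $i$.
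\end{itemize}
Let $\tF$ be the span of the initial forms of degree $1$ of $I$, and let $\tg_i(X,Y,a,\delta)$ be the initial form of $p_2x_i$. Setting $Y=\delta=0$ gives a system $F\subset\kappa[X]$ and a polynomial map $g(X,a)$. We also require:
\begin{itemize}
\item[(F3)] the only solution of $g(0,a)=0$ over $\bar\kappa$ is $a=0$.
\end{itemize}
We call the $y$ \emph{free variables} and the $a$ \emph{arrows}. A frame of positive level is \emph{normalized} if $\tF=F$ and $\tg=g$.
\end{Def}

We have $\tg(X,Y,0,0)=X$, and $v(p_2h)\ge v(h)$ for all $h$. Since $p_2$ fixes $I$, its associated graded map fixes $\tF$. In a normalized frame, therefore, $g(\cdot,a)\in G^\theta(F)$.

The \emph{truncation} of a frame to a level $\theta'>\theta$ is obtained by moving the $x_i$ and $a_j$ of weight $<\theta'$ into $y$ and $\delta$. It is a normalized frame. Its system is $F_{\theta'}$, and its map $g_{\theta'}$ is the corresponding restriction of $g$.

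\begin{Def}
A frame of level $\theta>0$ is \emph{full} if $G^\theta(F)$ is defined over $\kappa$ and there is a graded polynomial map $\alpha(X,\gamma)$ over $\kappa$ such that
\[
\gamma X=g\bigl(X,\alpha(X,\gamma)\bigr)\ \text{ for }\gamma\in G^\theta(F),\qquad\alpha(X,1)=0 .
\]
A frame of level $0$ is \emph{optimal} if all its truncations are full.
\end{Def}

Thus fullness says that every symmetry is realized by arrows. In a normalized full frame the orbit of the origin is the image of the finite map $a\mapsto g(0,a)$. Hence for such a frame, and for an optimal frame and any $\theta$, we have
\begin{equation}\label{eq:count}
c_F(\theta)=\#\{i:\omega_i\ge\theta\}-\#\{j:u_j\ge\theta\}.
\end{equation}

\begin{Lem}\label{Lem:forced}
Take a frame of level $\theta>0$. Let $\varphi$ be a local homomorphism from $R''$ to a regular local ring, equipped with a monomial valuation $w$ whose weights are all $\ge\theta$. If $w(\varphi x_i)\ge\omega_i$ and $w(\varphi p_2x_i)\ge\omega_i$ for all $i$, then $w(\varphi a_j)\ge u_j$ for all $j$.
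\end{Lem}

\begin{proof}
Suppose that $\rho=\min_jw(\varphi a_j)/u_j<1$. A monomial of weight $\ge\omega_i$ maps to an element of value $\ge\rho\omega_i$. Equality is possible only for monomials in $a$ alone of weight $\omega_i$. So the components of degree $\rho u_j$ of the $\varphi a_j$ form a nonzero solution of $g(0,a)=0$ in the domain $\gr_w$. This contradicts (F3).
\end{proof}

\begin{Rk}\label{Rk:groupoid}
Apply the lemma to the exchange of factors of $R''$, and to the map $p_{13}$ into the completed triple tensor product $R'[[a,\delta,a',\delta']]$. Both maps turn out to be filtered. So $\Spec\kappa[X,Y,a,\delta]$ is a groupoid over $\Spec\kappa[X,Y]$, with graded composition and inversion. If all $\omega_i,u_j>\theta$, then for reasons of degree the locus $\delta=0$ is a subgroupoid, and it fixes $Y$.
\end{Rk}

\begin{Lem}\label{Lem:normalize}
A full frame with $\tF=F$ can be normalized by adding to each $a_j$ terms of weight $u_j$ in the ideal $(y,\delta)$. This does not change $g$.
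\end{Lem}

\begin{proof}
The maps $X\mapsto\tg(X,Y,a,\delta)$ form a graded family in $G^\theta(F)$. By fullness $\tg=g(X,\psi)$, where $\psi(X,Y,a,\delta)$ is graded and vanishes for $a=\delta=0$. Put $\psi_0=\psi(X,0,a,0)$. Then $g(X,\psi_0)=g(X,a)$.

By (F3) the map $(X,a)\mapsto(X,g(X,a))$ is finite. So $(X,a)\mapsto(X,\psi_0)$ is finite of degree one, and hence an automorphism. Composing with its inverse, we may assume that $\psi\equiv a$ modulo $(Y,\delta)$. Now take lifts of the $\psi_j$ as the new arrows.
\end{proof}

\begin{Obs}\label{Obs:lower}
Call a positive level \emph{critical} if it has the form $(\lambda-\omega\cdot\beta-u\cdot\beta')/j$, where $\lambda\in\{1,\omega_1,\dots,\omega_n\}$, the $\beta,\beta'$ are multi-indices, and $j\ge1$. Critical levels accumulate only at $0$, and they include the weights of $\cU$. A normalized frame remains a frame when its level is lowered to the next critical level. Before that level is reached, it remains normalized and $G^\theta(F)$ does not change.

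Suppose that we pass in this way through all remaining critical levels, each time adding to $x_i$ and $a_j$ terms of the same weight in $(y,\delta)$. The orders of these terms tend to infinity. So the coordinates converge to a frame of level $0$, with the same $F$ and $g$.
\end{Obs}

\section{The center exists}\label{Sec:exists}

To \emph{enlarge the residue field} means to adjoin variables to $R'$ and complete at a maximal ideal whose residue field is a given finite extension of $\kappa$. This adds new coordinates to $y$ and $\delta$. It changes neither $\tF$ nor $\tg$.

In the next two lemmas we are given a frame of level $\theta>0$ with all $\omega_i,u_j>\theta$. We split its free variables as $y=(z,w)$. The group $G^\theta(\tF)$ acts on $Y$ through a linear space of translations.

\begin{Lem}\label{Lem:eliminate}
Suppose that $G^\theta(\tF)$ induces all translations of $W$. After enlarging the residue field, we can add to $x$ and $z$ terms of the same weight in the ideal $(w)$ so that $\tF$ becomes $F^+:=\tF|_{W=0}$. This preserves $F$ and $g$, and $c_{F^+}(\theta)=c_{\tF}(\theta)$.

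After a linear change of $y$, there is such a splitting for which $G^\theta(F^+)$ fixes $Z$.
\end{Lem}

\begin{proof}
Choose a graded family $\gamma(W)$ in $G^\theta(\tF)$ inducing the translation by $W$. The map $(X,Z,W)\mapsto\gamma(W)(X,Z,0)$ is a graded automorphism. It is the identity modulo $W$, and it pulls $\tF$ back to $F^+$. We lift it to $R'$. In the new coordinates the orbit of $G^\theta(\tF)$ is the product of $W$-space with the orbit of $G^\theta(F^+)$. For the last claim, let $Z$ be a basis of the linear forms in $Y$ fixed by $G^\theta(\tF)$.
\end{proof}

\begin{Lem}\label{Lem:add}
Suppose that $\tF=F^+\subset\kappa[X,Z]$ and that all truncations of the frame are full. After enlarging the residue field, there is a normalized full frame of level $\theta$ on some $R'[[t]]$, with system $F^+$ and with full truncations. Its weighted coordinates are $\gamma(t)(x,z)$ for a graded family $\gamma(t)$ in $G^\theta(F^+)$, and its free variables are $(w,t)$.
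\end{Lem}

\begin{proof}
Put $\Xi=(X,Z)$ and $G=G^\theta(F^+)$, and let $H\subset G$ be the stabilizer of $0$. We enlarge $\kappa$ so that the groups and maps below are defined over it. Put
\[
g_a(\Xi)=\bigl(\tg(X,Z,0,a,0),\,Z\bigr).
\]
This is a family in $G$, and it defines a groupoid by Remark~\ref{Rk:groupoid}.

\textbf{The arrows realize $H$.} We claim that $h\Xi=g_{\alpha}(\Xi)$ for $h\in H$, with a graded $\alpha=\alpha(\Xi,h)$ vanishing at $h=1$.

Let $\Lambda=\kappa[H]$. Consider graded $\Lambda$-points $\sigma$ of $H$ such that $\sigma\Xi$ is joined to $h\Xi$ by a graded arrow vanishing at $h=1$. We start with $\sigma=h$, and it suffices to reach $\sigma=1$. For $\theta'\ge\theta$, filter $\Lambda[\Xi]$ by order, giving $\Lambda$ order $0$ and raising to $\theta'$ all weights of variables that are below $\theta'$. Since $\sigma(0)=0$, the map $\sigma$ is filtered for $\theta'=\frac12$.

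Suppose that $\sigma$ is filtered for some $\theta'>\theta$. Let $X'$ be the variables of weight $\ge\theta'$ and let $X''$ be the others. The initial part of $\sigma X'$ has the form $\bar\sigma X'=X'+(\text{terms involving }X'')$, and it fixes $F_{\theta'}$. So $\bar\sigma$ is a $\Lambda[X'']$-point of $G^{\theta'}(F_{\theta'})$. Fullness of the truncation, applied to $\bar\sigma^{-1}$, gives
\[
X'=g_{\theta'}(\bar\sigma X',\alpha').
\]
Here $\alpha'$ is homogeneous both for the degree and for the order, and it vanishes when $X''=0$ and when $h=1$. Replace $\sigma\Xi$ by $g_{\alpha'}(\sigma\Xi)$. This is again a graded point of $H$, and now $\bar\sigma=1$. So the new $\sigma$ stays filtered down to the next critical level. After finitely many steps $\sigma$ is filtered for $\theta$. Being triangular, it is then the identity. This proves the claim.

\textbf{The remaining symmetries.} Let $\mathfrak g$ and $\mathfrak h$ be the images of $G$ and $H$ under the homomorphism given by the coordinates of weight $\theta$. Let $G^+$ be its kernel in $G$; it contains the $g_a$. Choose a graded family $\gamma(e)$ in $G$, with parameters $e$ of weight $\theta$, mapping isomorphically onto a complement of $\mathfrak h$ in $\mathfrak g$. The map $(e,\gamma^+,h)\mapsto\gamma(e)\gamma^+h$, where $\gamma^+\in G^+$, has surjective differential. So it has a graded section.

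An element $\gamma^+$ fixes $Z$ and restricts to an element of $G^{\theta'}(F)$, for $\theta'$ slightly above $\theta$. By fullness $\gamma^+(0)=g_a(0)$, where $a$ is a graded function of $\gamma^+$. Thus $\gamma^+\in g_aH$. Using the claim and composing arrows, we find that every element of $G$ acts as
\begin{equation}\label{eq:new}
\Xi\mapsto\gamma(e)\,g_{\alpha}(\Xi),
\end{equation}
where $e$ and $\alpha$ are graded polynomial functions of the element and of $\Xi$, vanishing at the identity.

\textbf{The new frame.} Adjoin variables $t$ of weight $\theta$, as many as there are parameters $e$. Take the coordinates in the statement and the arrows $(a,e)$, where $e=p_2t-t$. The initial forms of $I$ are still $F^+$. The new map $g$ is $\gamma(e)g_a(\Xi)$, so \eqref{eq:new} says that the frame is full. If $\gamma(e)g_a(0)=0$, then $\gamma(e)g_a\in H$. This forces $e=0$, and then $a=0$, which proves (F3). The truncations have the same $F_{\theta'}$ and $g_{\theta'}$ as before. Finally we apply Lemma~\ref{Lem:normalize}.
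\end{proof}

Call a frame \emph{prepared} if it is normalized, it and its truncations are full, its system is minimal, and $\kappa$ is finite over the residue field $k$ of $R$.

\begin{Con}\label{Con:run}
Start on $R'=R$ at level $\frac12$ with all variables free. Apply Lemma~\ref{Lem:eliminate}, with the splitting given by its last sentence, and then Lemma~\ref{Lem:add}. The result is a prepared frame. Lower the level to the next critical one and repeat.

A step is \emph{idle} if both $z$ and $t$ are empty. In an idle step the change of coordinates is $x\mapsto\gamma(y)x$, where $\gamma(Y)$ is a graded family in $\cU$ with $\tF=F\circ\gamma(Y)$. Only the class of $\gamma$ in $G(F)\backslash\cU$ is determined. Whenever a new $F$ appears, we enlarge the residue field so that $G(F)$ and a graded section of $\cU\to G(F)\backslash\cU$ are defined over it. In idle steps we always take $\gamma$ in the image of this section. Otherwise we enlarge the residue field only when necessary.
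\end{Con}

\begin{Prop}\label{Prop:exists}
Let a prepared frame of level $\theta_0$ with system $F^0$ be given. After adjoining finitely many variables, there is an optimal frame whose system $F$ is minimal and satisfies $F_{\theta_0}=F^0$ and $c_F(0)\le m:=\dim R$. Its residue field is finite over $k$.
\end{Prop}

\begin{proof}
We continue Construction~\ref{Con:run} from the given frame. At each stage
\begin{equation}\label{eq:dim}
\#x-\#a=m+\#\delta-\#y .
\end{equation}

\textbf{Suppose that almost all steps are idle.} We show that the residue field is enlarged only finitely often. Once $F$ is fixed, Lemma~\ref{Lem:add} needs an enlargement only at the finitely many levels where $G^\theta(F)$ changes. So consider a step of level $\theta$ such that it and all later steps are idle. We claim that its family $\gamma(Y)$ is defined over the current field $\kappa$.

Choose $f_i\in I$ whose initial forms $\tilde f_i$ restrict to a basis $\bar f_i$ of $F$. Then $\tilde f_i=\bar f_i\circ\gamma(Y)$. The map $\gamma\mapsto(\bar f_i\circ\gamma)_i$ is finite and radicial from $G(F)\backslash\cU$ onto a closed orbit. So there is a power $Q$ of the characteristic exponent $p$ such that
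\begin{equation}\label{eq:radicial}
\text{$h^Q$ is a polynomial in the coefficients of the $\bar f_i\circ\gamma$, for every $h\in\kappa[G(F)\backslash\cU]$.}
\end{equation}
If $p=1$ the claim follows. Otherwise, let $\zeta$ be the free variables created by later enlargements. Let $\nu$ be the valuation of level $\theta$, extended to the later charts by giving $\zeta$ weight $0$. Its graded ring is $O[X,Y]$, where $O$ is a completed local ring of a smooth $\kappa$-algebra, with parameters $\zeta$.

The later coordinate changes preserve $\nu$. Indeed, assume this up to some step. As $\nu(f_i)\ge1$, the coefficient of $X^\beta$ in the initial form of $f_i$ at that step has $\nu$-value at least $1-\omega\cdot\beta$. By \eqref{eq:radicial} and our use of the section, each coordinate of weight $w$ of the next change has $\nu$-value at least $w$.

So at a later stage the $\nu$-initial forms of the weighted coordinates are $\gamma'(Y)X$, with $\gamma'\in\cU(O[Y])$. Condition (F1) at that stage gives $\tilde f_i\equiv\bar f_i\circ\gamma'$ modulo $\mm_O^N$, where $N\to\infty$ as the level tends to $0$. By \eqref{eq:radicial}, each coefficient $\mu$ of $h(\gamma(Y))$ satisfies $\mu^Q\in\kappa$, and $\mu^Q$ is a $Q$-th power modulo $\mm_O^N$. If $\mu\notin\kappa$, then some $\mu_1=\mu^{p^j}$ with $p\le p^j\le Q$ lies in $\kappa\smallsetminus\kappa^p$. For $N\ge2Q$ it is a $p$-th power modulo $\mm_O^2$. A derivation of $\kappa$ sending $\mu_1$ to $1$ extends to $O$, and gives $1\in\mm_O$. This contradiction proves the claim.

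By Observation~\ref{Obs:lower} the frames now converge to an optimal frame. In the quotient $\kappa[[\delta]]=R''/(x,y,a)$ the $p_2x_i$ vanish. The elements $p_2x$ and $p_2y$ generate an ideal of finite colength there, because $\kappa/k$ is finite. Hence $\#y\ge\#\delta$, and $c_F(0)\le m$ by \eqref{eq:count} and \eqref{eq:dim}.

\textbf{Almost all steps are idle.} It suffices to bound $c_F(0)$ over all the prepared frames that occur. Indeed, Lemma~\ref{Lem:subsequence} then bounds $\#x$, and $\#a\le\#x$ by (F3).

First let $k$ have characteristic zero or a finite $p$-basis. The space $\Omega_{\kappa/k}$ is the quotient of the span of $a,\delta$ by the linear parts of $p_2x-x$ and $p_2y-y$. In a normalized frame the former do not involve $\delta$. So $\#\delta-\#y\le\dim\Omega_{\kappa/k}$, which is at most the size of a $p$-basis of $k$. As $c_F(0)\le c_F(\theta)=\#x-\#a$, we conclude by \eqref{eq:dim}. The proposition is thus proved for such $k$.

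In general, fix one of the prepared frames, with residue field $\kappa$. Let $k_1$ be obtained from $k$ by adjoining all $p$-power roots of all but finitely many elements of a $p$-basis. If we omit enough elements, $\kappa\otimes_kk_1$ is reduced. Choose a flat complete local $R$-algebra $R_1$ with maximal ideal $\mm_RR_1$ and residue field $k_1$ \cite[$0_{\rm III}$, 10.3.1]{EGA}. Our frame pulls back to a prepared frame for $IR_1$ with the same system. Since $k_1$ has a finite $p$-basis, the case already proved and Observation~\ref{Obs:restrict} give $c_F(0)\le m$.
\end{proof}

\section{The center is unique and algebraic}\label{Sec:unique}

\begin{Prop}\label{Prop:unique}
Let $(x,y;a,\delta)$ and $(x',y';a',\delta')$ be optimal frames on the same formal chart. There are tuples $\mathbf a,\mathbf a'$ in $R''$, with the weights of $a,a'$, such that:
\begin{enumerate}
\item $\mathbf a$ is part of a system of coordinates over $p_2(R')$, and $\mathbf a'$ is part of one over $p_1(R')$;
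\item $(p_2x',\mathbf a)$ and $(p_1x,\mathbf a')$ generate the same filtration;
\item the initial forms of $p_1x$, taken at the closed point and modulo $X'$, are $g(0,\mathbf a)$.
\end{enumerate}
In particular $c_F=c_{F'}$.
\end{Prop}

\begin{proof}
Let $v_\theta,v'_\theta$ be the valuations on $R'$ given by the truncations to level $\theta$. We construct $R$-endomorphisms $\sigma,\sigma'$ of $R'$, trivial on the residue field, with $v'_\theta\circ\sigma\ge v_\theta$ and $v_\theta\circ\sigma'\ge v'_\theta$. For $\theta=\frac12$ we take the identity.

Suppose that they are given at level $\theta$. Applying $\sigma$ to the coefficients of $p_2\colon R'\to R'[[a,\delta]]$ gives a homomorphism $\tilde\sigma$, and
\[
(\tilde\sigma,\mathrm{id})\colon R''\longrightarrow R'[[a,\delta]]
\]
is an isomorphism. Through it, $v'_\theta$ and the truncated weights of $a,\delta$ define a valuation $w$ on $R''$. It satisfies $w\circ p_1\ge v_\theta$ and $w\circ p_2=v'_\theta$. Symmetrically, $\sigma'$ defines a valuation $w'$. Lemma~\ref{Lem:forced}, applied to the pair of maps $(p_1\sigma',p_2)$, gives $w\ge w'$. By symmetry $w=w'$.

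Let $\varphi(X',Y')$ be the initial forms of the $\sigma x_i$ with $\omega_i\ge\theta$. The initial forms of the corresponding $p_1x_i$ are
\[
E=g_\theta\bigl(\varphi(X',Y'),a\bigr).
\]
As $w=w'$, they are part of a system of graded coordinates $(E,E')$ of $\gr_wR''$. The initial forms of $I$ span $F_\theta(E)=F'_\theta(X')$. So the substitution $Y'\mapsto Y'+T$, with new variables $T$ of weight $\theta$, fixes them. It therefore acts on $E$ by a $\kappa[E',T]$-point of $G^\theta(F_\theta)$. By fullness it sends $E$ to $g_\theta(E,\alpha)$, where $\alpha$ is graded and lies in $(T)$. Putting $a=\delta=0$ and $T=-Y'$, we get
\[
\varphi(X',0)=g_\theta\bigl(\varphi(X',Y'),\alpha_0\bigr),\qquad\alpha_0\in(Y').
\]
Replace $\sigma$ by the value of $\tilde\sigma$ at $\delta=0$ and at a lift of $a=\alpha_0$. The new $\varphi$ does not involve $Y'$. Hence the inequality for $\sigma$ persists down to the next level that is a weight or has the form $(\omega_i-\omega'\cdot\beta)/j$. We treat $\sigma'$ in the same way and continue.

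As in Observation~\ref{Obs:lower}, the maps converge, and the limits satisfy the inequalities at all levels. Let $\mathbf a,\mathbf a'$ be the coordinates on $R''$ that they define. Letting $\theta\to0$ in $w=w'$ gives (2), and (1) and (3) hold by construction. By (2) the lists $(\omega',u)$ and $(\omega,u')$ agree up to order. So $c_F=c_{F'}$ by \eqref{eq:count}.
\end{proof}

Now let $S$ be a quasi-excellent scheme.

\begin{Def}
An \emph{optimal chart} is a smooth morphism $S'\to S$ with a center $J$ on $S'$ which, at every point of $V(J)$, is given by an optimal frame.
\end{Def}

Here we use a minimal presentation $R/I$ of the completed local ring of $S$. All weights are $<1$ and $I\subset J_1$, so the conditions on a frame can be read off modulo $I$. They depend neither on the presentation nor on the generators of $J$. Optimal charts pull back under smooth morphisms to $S'$ and under regular morphisms to $S$.

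\begin{Def}\label{Def:link}
Two charts $(S_1,J^1)$ and $(S_2,J^2)$, with local generators $x^1$ and $x^2$, are \emph{linked} if $V(J^1)\times_SV(J^2)$ is covered by smooth morphisms $W\to S_1\times_SS_2$ carrying centers $J^W$ as follows.
\begin{enumerate}
\item For $i=1,2$, the center $J^W$ is generated by $x^i$ and a tuple $a^i$ of $d_i$ functions such that the resulting map $W\to S_i\times\IA^{d_i}$ is smooth.
\item For $\lambda\gg0$ we have $J^W_\lambda=\sum x\,J^W_{\lambda-\omega(x)}$, where $x$ runs through $x^1$ and $x^2$.
\end{enumerate}
\end{Def}

\begin{Obs}\label{Obs:smallest}
By (2), $V(J^W)$ is the preimage of $V(J^1)\times_SV(J^2)$ as a set. Moreover, the initial forms of $x^2$ modulo $x^1$ have no nontrivial zero in $a^1$. Let $W'\to W$ be any morphism, and let $L$ be a center on $W'$ containing $J^1$ and $J^2$. Then $L$ contains $J^W$. This follows from the proof of Lemma~\ref{Lem:forced}, applied to the truncations of $L$ to small levels; that proof uses only degrees $<1$, where the graded ring is polynomial.

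In particular the centers $J^W$ agree on overlaps. They descend to a filtration $J^{12}$ on $S_1\times_SS_2$, which is trivial outside $V(J^1)\times_SV(J^2)$.
\end{Obs}

\begin{Thm}\label{Thm:charts}
Let $q$ be a point of a quasi-excellent scheme $S$.
\begin{enumerate}
\item There is an optimal chart $(S',J)$ with a point $q'\in V(J)$ over $q$ at which the system is minimal.
\item Any two optimal charts are linked. The function $c_q:=c_F$ depends only on $q$, is preserved by regular morphisms, and satisfies $c_q(0)\le\edim\cO_{S,q}$.
\item After passing to \'etale neighborhoods of $q$ and $q'$, the map $V(J)\to S$ is a finite surjection followed by a smooth surjection onto a closed subscheme $Z\subset S$.
\end{enumerate}
\end{Thm}

\begin{proof}
\textbf{Algebraization.} Proposition~\ref{Prop:exists} gives an optimal frame at a point $q'$ of some $\IA^N_S$, closed in the fiber over $q$. For each of the finitely many weights $\lambda<1$ of monomials, generate $J_\lambda$ by the monomials with weight in $[\lambda,\lambda+\frac12]$, and choose generators of the relations among them. Bijectivity of $\cO_V[X]\to\gr_J$ in degree $\lambda$ means that, in these relations, the monomials of weight $\lambda$ have coefficients in $(x)$.

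These statements form a finite system of equations. We approximate $x$ and the relations by (A). By (B), the new relations still generate all relations, and $V(x)$ is still regular at $q'$. We obtain a center $J$ on an \'etale neighborhood $S'$ of $q'$; here we use that the regular locus of $V$ is open.

Fix a level below all the weights. If the approximation is close enough, the new $x$ and the old $y,a,\delta$ form a normalized frame of that level, with the same $F$ and $g$. Since $J$ is a center, $\tF=F$ at all lower levels. Lemma~\ref{Lem:normalize} and Observation~\ref{Obs:lower} then give an optimal frame for $J$ at $q'$.

\textbf{Nearby points.} By (A) we may take the arrows to be functions on an \'etale neighborhood of $(q',q')$ which vanish on the diagonal and satisfy (F2). Condition (F3) is open. So we have frames of level $0$, with data $F^{r},g^{r}$, at all points $r\in V$ near $q'$.

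Fix $\theta$; only finitely many values matter. Identify $G^\theta(F_\theta)$ with a graded affine space $\IA^l$, and lift the coefficients of $\alpha$ to $\cO_V$. Then $\gamma\mapsto g^{r}_\theta(\cdot,\alpha(\cdot,\gamma))$ is a graded morphism $\IA^l\to G^\theta(F^{r}_\theta)$. Its differential is injective at $r=q'$, and hence nearby. Also $\dim G^\theta(F^{r}_\theta)\le l$ nearby, because these groups are the reduced fibers of a graded closed subscheme of $\cU^\theta\times V$. So the morphism is an isomorphism, and the truncated frame at $r$ is full. This proves (1).

\textbf{Linking.} Let $z$ be a point of $V(J^1)\times_SV(J^2)$, and pull both centers back to $T=S_1\times_SS_2$. Proposition~\ref{Prop:unique} gives $\mathbf a,\mathbf a'$ in the completion of $T\times_ST$ at $(z,z)$. By (A) we approximate them, together with the equations expressing its part (2), on an \'etale neighborhood $W$. This $W$ is smooth over $S_1\times_SS_2$ and satisfies Definition~\ref{Def:link}(1).

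By Proposition~\ref{Prop:unique}(3) and (F3), the equality in Definition~\ref{Def:link}(2) holds in $\gr_{J^W}$ at our point. By Krull's intersection theorem it holds in the local ring, and hence on a neighborhood. The assertions on $c_q$ follow from Propositions~\ref{Prop:exists} and~\ref{Prop:unique}.

\textbf{The image.} Since the chart is linked with itself, all fibers of $V\to S$ have pure dimension $e=N-\#a$. Choose $e$ functions vanishing at $q'$ that make $V\to\IA^e_S$ quasi-finite there. On strict henselizations this map is finite. Its image is irreducible, because $V$ is regular.

The generic point of the image is generic in its fiber over a prime $\mathfrak p$ of $\cO^{sh}_{S,q}$. The preimage of $V(\mathfrak p)$ in the strict henselization of $\IA^e_S$ is irreducible, because $\cO^{sh}_{S,q}/\mathfrak p$ is geometrically unibranch. So the image equals this preimage. Spreading out gives (3).
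\end{proof}

\section{Linked weighted blow-ups}\label{Sec:blowup}

Let $S$ be a quasi-excellent stack and $Z\subset S$ a closed subset. Suppose that $Z$ is covered by finitely many affine optimal charts as in Theorem~\ref{Thm:charts}(3), taken over a smooth cover of $S$. We assume that the closed set in that statement is, in each case, the preimage of $Z$. We add charts with trivial center covering $S\smallsetminus Z$, and write $(S',J)$ for the disjoint union. Let $J''$ be the filtration on $S''=S'\times_SS'$ given by Observation~\ref{Obs:smallest}. Let $\ell$ be a common denominator of the weights of all coordinates and arrows.

\begin{Con}
Consider the degenerations to the weighted normal cones
\[
B=\Spec_{S'}\bigoplus_{n\in\IZ}J_{n/\ell}\,s^{-n},\qquad
B''=\Spec_{S''}\bigoplus_{n\in\IZ}J''_{n/\ell}\,s^{-n}.
\]
Over a cover $W$ as in Definition~\ref{Def:link}, the second space is $W\times_{S'\times\IA^d}(B\times\IA^d)$. So both projections $B''\to B$ are smooth. By Definition~\ref{Def:link}(2),
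\begin{equation}\label{eq:finite}
B''\longrightarrow B\times_{S\times\IA^1}B\quad\text{is finite.}
\end{equation}
On $S''\times_{S'}S''$, the filtration generated by $p_{12}^*J''$ and $p_{23}^*J''$ is smooth-locally a center, and its degeneration is $B''\times_BB''$. By Observation~\ref{Obs:smallest} it contains $p_{13}^*J''$. This gives a composition law on $B''$, and the same observation gives the unit and the inverse. The groupoid axioms hold where $s\ne0$, and hence everywhere.

We obtain an Artin stack $\cB=[B/B'']$ with an action of $\Gm$. Its open part $s\ne0$ is $S\times\Gm$. The \emph{vertex} $V(J)\times\IA^1\subset B$ is defined by the transformed variables $x_i'=x_is^{-\ell\omega_i}$. Let $\cV\subset\cB$ be its image.
\end{Con}

\begin{Def}
The \emph{linked weighted blow-up} is $\Bl_J(S):=[(\cB\smallsetminus\cV)/\Gm]$.
\end{Def}

The local description of $B''$ shows that a point of $\cB$ with $s=0$ over $q\in Z$ can be represented over any point of $V(J)$ above $q$. It also shows that the vertices correspond. So adding further charts changes neither $\cB$ nor $\cV$. For fixed $\ell$, the blow-up is therefore independent of the charts and commutes with regular base change.

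The next proposition includes Theorem~\ref{Thm:Main1}\eqref{It:proper}.

\begin{Prop}\label{Prop:proper}
The set $\cV$ is closed. The morphism $\Bl_J(S)\to S$ is proper with finite diagonal. It is an isomorphism over $S\smallsetminus Z$, whose preimage is dense. If $S$ is a scheme, every point over $q\in S$ is represented by some $b\in B$ with $\dim\cO_{B,b}\le\dim\cO_{S,q}$.
\end{Prop}

\begin{proof}
We may assume that $S$ is an affine scheme. Let $O$ be a valuation ring with algebraically closed fraction field and valuation $v$. Its points lift through smooth surjections and through finite surjections. By \eqref{eq:finite}, two $O$-points of $B$ with the same image in $S$ and the same $s\ne0$ are isomorphic in $\cB$.

\textbf{Closedness.} The part of $\cV$ where $s\ne0$ is $Z\times\Gm$. It is dense in $\cV$, since $B''\to B$ is flat. Consider an $O$-point of $B$ with $s\ne0$ lying over $Z$. Its image in $Z$ lifts to $V(J)$, and hence to a point of the vertex with the same $s$. So the whole $O$-point lies in $\cV$, and $\cV$ is closed. We also see that the dense open part $s\ne0$ of $\Bl_J(S)$ is $S\smallsetminus Z$.

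\textbf{Properness.} It suffices to check the valuative criterion for points $P\in S(O)$ whose generic point is outside $Z$. We may assume that $v$ is nontrivial. For a lift $P'\in S'(O)$ put
\[
\tau(P')=\min_i\frac{v(x_i(P'))}{\ell\omega_i},
\]
with $\tau=0$ on trivial charts. The points of $B(O)$ over $P'$ correspond to the $s\in O$ with $v(s)\le\tau(P')$.

The closed point of such a point lies in $\cV$ if and only if some lift $P''$ of $P$ has $\tau(P'')>v(s)$. Indeed, such a $P''$ gives an isomorphic point which specializes to the vertex. Conversely, an arrow from the closed point to the vertex lifts to $O$ by smoothness, and its target provides $P''$.

So the extensions of $P$ to $\Bl_J(S)$ are given by the pairs $(P',s)$ with $v(s)=\tau(P')=\max\tau$. Any two are isomorphic after multiplying $s$ by a unit. It remains to see that the maximum exists.

The values of $\tau$ are bounded, since the ideal of $Z$ maps into $(x)$ and does not vanish at $P$. By (C) they have a supremum $\tau_0$ in the value group $\Gamma$. Over an elementary extension there is a lift for which $\tau_0-\tau$ is smaller than every positive element of $\Gamma$. Divide the value group by its convex subgroup of such infinitesimals. This gives an extension of $O$ over which $\tau_0$ is attained. By model completeness it is attained over $O$.

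The diagonal is now proper. It is affine by \eqref{eq:finite}, and so it is finite.

\textbf{Dimension.} Take a chart of relative dimension $N$ over $S$. Its part of $B$ has generic relative dimension $N+1$ over $S$. The orbits outside $\cV$ have dimension $N+1$, because the stabilizers are finite. Choose $b$ generic in its orbit and apply the dimension inequality.
\end{proof}

\section{The invariant drops}\label{Sec:drops}

Let $S$ be reduced, excellent and locally equidimensional. These properties pass to smooth covers and to completed local rings. They also pass to $B$, by the dimension formula. Define
\[
\varepsilon(q):=\edim\cO_{S,q}-\dim\cO_{S,q},\qquad\inv(q):=\bigl(\varepsilon(q),c_q\bigr).
\]
We order invariants lexicographically, using $\prec$ on the second entry. The invariant is preserved by regular morphisms, so it is defined on stacks. Its smallest value $(0,0)$ is taken exactly at the regular points. By Proposition~\ref{Prop:wellordered} and Theorem~\ref{Thm:charts}(2),
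\begin{equation}\label{eq:wo}
\text{the invariants of points of embedding dimension $\le m$ form a well-ordered set.}
\end{equation}

\begin{Prop}\label{Prop:drop}
Every point of $\Bl_J(S)$ over $q\in Z$ has invariant smaller than $\inv(q)$.
\end{Prop}

\begin{proof}
Represent the point by $b\in B$, lying over a point $q'$ where the system $F$ is minimal. After a smooth base change we may assume that $b$ is a rational point of the fiber. We may also replace $S'$ by its completed local ring $R'/IR'$, where $R'$ has parameters $(x,y)$. Then $B$ has pure codimension $\varepsilon(q)$ in the regular scheme
\[
\Spec R'[s,x']/(x_i-s^{\ell\omega_i}x_i').
\]
Its ideal $I_b$ contains $f'=s^{-\ell}f$ for every $f\in I$. Modulo $(s,y)$, the element $f'$ is the initial form $\bar f(x')\in F$. Regular parameters at $b$ are $s$, $y$ and $z_i=x_i'-b_i$, where $b_i\in R'$ lifts $x_i'(b)$.

If $I_b\not\subset\mm_b^2$, then $\varepsilon(b)<\varepsilon(q)$. So assume that $I_b\subset\mm_b^2$ and that $c_b\prec c_q$ fails. We shall show that $b$ maps into $\cV$.

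We carry out Construction~\ref{Con:run} for $I_b$, stopping also at the levels $\omega_i$, and we make the choices in it ourselves. Modulo $(s,y)$, each formal chart is a completion of $O[z]$, where the regular local ring $O$ contains the adjoined variables. We lift constants so that their images lie in $O$. Grade $O[z]$ by giving $O$ degree $0$ and $z_i$ degree $\omega_i$. We claim that on arriving at level $\theta$ we can have the following situation.
\begin{itemize}
\item The weighted coordinates are elements $\eta_i$ of weight $\omega_i$, one for each $\omega_i>\theta$. Their images in $O[z]$ are $z_i+(\text{terms of lower degree})$.
\item The free variables are the remaining $z_j$, together with $s$, $y$ and the parameters of $O$.
\item We have $c_b=c_q$ above $\theta$.
\end{itemize}
This holds at level $\frac12$. Assume it at level $\theta$, and let $w$ denote all free variables except the $z_j$ with $\omega_j=\theta$. Modulo $w$, each $f'$ is a polynomial of degree $\le1$ in the remaining coordinates, and its part of degree $1$ is the restriction of $\bar f$. By (F1) it has no terms of lower degree. Hence
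\[
\tF|_{W=0}\supset F_\theta .
\]
An element of $G^\theta(\tF)$ which fixes $W$ therefore restricts to an element of $G^\theta(F_\theta)$. So $c_{\tF}(\theta)\ge c_q(\theta)$, and equality forces $G^\theta(\tF)$ to induce all translations of $W$. By Lemma~\ref{Lem:eliminate} and Proposition~\ref{Prop:exists} we have $c_{\tF}(\theta)=c_b(\theta)$. Since $c_b\prec c_q$ fails, equality holds.

We now eliminate $w$ by Lemma~\ref{Lem:eliminate}. The new system contains $F_\theta$, so it is minimal. The coordinates change by terms of the same weight which involve $w$. These terms have lower degree, since the images of the $w$ have degree $<\theta$. The change in Lemma~\ref{Lem:add} also adds only terms of lower degree. At the levels passed before the next stop, the inclusion of systems gives $c_b\ge c_q$, and so again equality. This proves the claim.

After the step at the smallest $\omega_i$, reduce modulo all free variables. We get $\eta=\gamma(x')$ for a triangular $\gamma$ with $\gamma(b)=0$. As above, (F1) gives $\bar f(x')=\bar f(\eta)$, so $\gamma\in G(F)$. Thus $b\in G(F)\cdot0$, and by fullness $b=g(0,a)$ for some value of the arrows. The center generated by $(x,a)$ contains $J''$, by Observation~\ref{Obs:smallest}. So this value of $a$ gives a point of $B''$ joining the vertex to $b$. Hence $b$ maps into $\cV$, which is a contradiction.
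\end{proof}

\begin{Prop}\label{Prop:usc}
Let $S$ be a scheme, let $q\in S$, and let $Z$ be as in Theorem~\ref{Thm:charts}(3). Near $q$, the invariant equals $\inv(q)$ on $Z$ and is smaller outside $Z$.
\end{Prop}

\begin{proof}
Fix $m$ and consider all pairs $(S,q)$ with $\edim\cO_{S,q}\le m$. By \eqref{eq:wo} we may use induction on $\inv(q)$. At a regular point the center has no coordinates, and the statement says that the regular locus is open.

Let $q$ be singular. Along $V(J)$ the function $c$ is constant by \eqref{eq:count}. So is $\varepsilon=\#x-\operatorname{codim}V(J)$. Now form $\Bl_J(S)$. By Propositions~\ref{Prop:proper} and~\ref{Prop:drop}, each point over $q$ is represented by some $b$ with $\inv(b)<\inv(q)$ and
\[
\edim\cO_{B,b}=\varepsilon(b)+\dim\cO_{B,b}\le m.
\]
By induction, the invariant is smaller than $\inv(q)$ on an open set containing the fiber over $q$. By properness this open set contains the preimage of a neighborhood of $q$. As the blow-up is an isomorphism outside $Z$, the claim follows.
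\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main1}]
By Proposition~\ref{Prop:usc} the invariant is upper semicontinuous. It attains its maximum on a closed set $Z$, which is locally the image of the center of an optimal chart. This set consists of singular points, so it is nowhere dense. Part \eqref{It:center} now follows from Theorem~\ref{Thm:charts}. Parts \eqref{It:proper} and \eqref{It:drop} are Propositions~\ref{Prop:proper} and~\ref{Prop:drop}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main2}]
The normalization $S_0\to S$ is finite and commutes with regular morphisms. The completed local rings of a normal quasi-excellent scheme are domains, so $S_0$ is excellent and locally equidimensional.

While $S_i$ is singular, let $S_{i+1}$ be its blow-up along the locus where the invariant takes its maximal value $(\varepsilon,c)$. For $\ell$ we take the least common denominator of the jumps of $c$ and of the weights of all minimal systems $F$ with $c_F=c$. This number exists by Proposition~\ref{Prop:wellordered}, and by \eqref{eq:count} it also clears the weights of the arrows. It depends only on $c$. So under a regular morphism $T\to S_i$ the step pulls back to the step for $T$ if the image meets the center, and to an isomorphism otherwise. This gives (2) and (3), provided that the sequence stops.

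To see that it stops, we may assume that $S_0$ is a scheme. First let it be local, with closed point of embedding dimension $m$. By Propositions~\ref{Prop:proper}, \ref{Prop:drop} and~\ref{Prop:usc}, every point of every $S_i$ is represented by a point of embedding dimension $\le m$. The maximal invariant strictly decreases, so the sequence is finite by \eqref{eq:wo}.

In general, let $q\in S_0$. At each stage of the finite sequence for $\cO_{S_0,q}$, remove from $S_0$ the image of the locus where the invariant exceeds its maximum over $\cO_{S_0,q}$. This image is closed and misses $q$. We obtain a neighborhood of $q$ whose sequence is finite. Finitely many such neighborhoods cover $S_0$, and each global step is nontrivial over one of them. So the sequence stops, and its last term is regular.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AQS} D.~Abramovich, M.~H.~Quek, B.~Schober, \emph{Resolving plane curves using stack-theoretic blow-ups}, arXiv:2412.16426.

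\bibitem{AQS2} D.~Abramovich, M.~H.~Quek, B.~Schober, \emph{Torus actions, weighted blow-ups, and desingularization of plane curves}, arXiv:2507.01232.

\bibitem{ATW} D.~Abramovich, M.~Temkin, J.~W{\l}odarczyk, \emph{Functorial embedded resolution via weighted blowings up}, Algebra Number Theory 18 (2024), 1557--1587.

\bibitem{Ber} D.~Bergh, \emph{Functorial destackification of tame stacks with abelian stabilisers}, Compos. Math. 153 (2017).

\bibitem{CdJ} B.~Conrad, A.~J.~de Jong, \emph{Approximation of versal deformations}, J. Algebra 255 (2002).

\bibitem{CP} V.~Cossart, O.~Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra 529 (2019).

\bibitem{dJ} A.~J.~de Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier 47 (1997).

\bibitem{Gir} J.~Giraud, \emph{Contact maximal en caract\'eristique positive}, Ann. Sci. \'Ecole Norm. Sup. (4) 8 (1975).

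\bibitem{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique} III$_1$ and IV$_2$, Publ. Math. IH\'ES 11 (1961) and 24 (1965).

\bibitem{HHM} D.~Haskell, E.~Hrushovski, D.~Macpherson, \emph{Definable sets in algebraically closed valued fields: elimination of imaginaries}, J. Reine Angew. Math. 597 (2006).

\bibitem{Hir} H.~Hironaka, \emph{Characteristic polyhedra of singularities}, J. Math. Kyoto Univ. 7 (1967).

\bibitem{Hu} Y.~Hu, \emph{Resolution of singularities in arbitrary characteristic}, arXiv:2203.03842.

\bibitem{ILO} L.~Illusie, Y.~Laszlo, F.~Orgogozo (eds.), \emph{Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}, Ast\'erisque 363--364 (2014).

\bibitem{McQ} M.~McQuillan (with G.~Marzo), \emph{Very functorial, very fast, and very easy resolution of singularities}, Geom. Funct. Anal. 30 (2020).

\bibitem{PS} A.~Perry, S.~Schreieder, \emph{Resolution of singularities in large characteristic}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

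\bibitem{Pop} D.~Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. 104 (1986).

\bibitem{QR} M.~H.~Quek, D.~Rydh, \emph{Weighted blow-ups}, preprint, 2022.

\bibitem{Tem12} M.~Temkin, \emph{Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case}, Duke Math. J. 161 (2012).

\bibitem{Tem23} M.~Temkin, \emph{Relative and logarithmic resolution of singularities}, arXiv:2303.00407.

\bibitem{Tem25} M.~Temkin, \emph{Dream resolution and principalization II: excellent schemes}, arXiv:2507.11698.

\bibitem{Tian} C.~Tian, \emph{Resolution of singularities in positive characteristic: Frobenius--Hasse towers and exceptional-history descent}, arXiv:2608.20066.

\bibitem{Wlo} J.~W{\l}odarczyk, \emph{Functorial resolution by torus actions}, arXiv:2203.03090.

\end{thebibliography}

\end{document}
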